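# Khintchine's theorem on submanifolds of flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Khintchine's theorem for a random point on a non-degenerate analytic submanifold $M$ of an arbitrary rational flag variety $X$. If $M$ lies in no smaller flag variety, the integral test is that of $X$. If $M$ is defined over the real algebraic numbers, we determine its behaviour in all cases, in terms of a rational subgroup attached to $M$. Without either hypothesis, there may be no such test.

## 1. Introduction

This article extends de Saxcé's Khintchine theorem for flag varieties [dS] to submanifolds. We keep his setting. Let $G$ be a connected semisimple $\mathbb Q$-group, $P$ a parabolic $\mathbb Q$-subgroup and $X=P\backslash G$, with its Carnot–Carathéodory distance $d$. The height $H$ comes from an embedding $Pg\mapsto g^{-1}[e_\chi]$ in $\mathbb P(V_\chi)$, where $V_\chi$ is irreducible of highest weight $\chi$. In the Lie algebra of a maximal $\mathbb Q$-split torus of $P$, let $Y$ be the element on which the simple roots of the Levi factor vanish and the others equal $-1$. Put $a_t=e^{tY}$ and $\beta=-1/\chi(Y)$.

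*We assume, as we may, that $P$ contains no $\mathbb Q$-simple factor of $G$. Submanifolds are connected, analytic and of positive dimension. We write $\overline{\mathbb Q}$ for the real algebraic numbers.*

### 1.1. Main results

Let $\psi$ be positive and non-increasing. A point $x$ is *$\psi$-approximable* if
$$d(x,v)\le H(v)^{-\beta}\psi(H(v))$$
for infinitely many $v\in X(\mathbb Q)$. We say that $M\subset X(\mathbb R)$ *satisfies Khintchine's theorem with exponents* $a>0$, $b\ge1$ if, for every $\psi$, almost no point or almost every point of $M$ is $\psi$-approximable, according as
$$I(\psi)=\int_e^\infty\psi(u)^{a/\beta}(\log\log u)^{b-1}\frac{du}u$$
converges or diverges.

De Saxcé proved this for $M=X(\mathbb R)$, with explicit exponents $(a_\chi,b_\chi)$ [dS, Théorème 1.2]. For $M$ *non-degenerate*, that is, contained in no proper Schubert variety, he proved that almost every point has Diophantine exponent $\beta$ [dS, Théorème 1.7]. This does not detect logarithmic factors.

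In projective space, Khintchine's theorem on submanifolds is due to Beresnevich [Be], Beresnevich and Yang [BY], and Beresnevich and Datta [BD]. For other flag varieties, the Khintchine and Schmidt theorems of [FKMS, Pf, PY] concern Lebesgue measure on the whole variety.

Call $\operatorname{Ad}(s^{-1})Y$ a *grading* at the point $x=Ps$. For a connected reductive $\mathbb R$-subgroup $F\subset G$, let $X_F$ be the set of points having a grading in $\operatorname{Lie}F$. It is a finite union of flag varieties of $F$.

**Theorem 1.1** (Khintchine's theorem on a submanifold). *A non-degenerate submanifold contained in no $X_F$ with $F\ne G$ satisfies Khintchine's theorem with exponents $(a_\chi,b_\chi)$.*

In general the exponents change. A *rational hull* of $M$ is a connected reductive $\mathbb Q$-subgroup $F$ of minimal dimension such that $M\subset X_F$. Suppose $F$ is semisimple and $\mathbb Q$-isotropic. Let $(Y_i)$ be the basis dual to its simple $\mathbb Q$-roots, and $\rho_F$ the sum of its positive $\mathbb Q$-roots, with multiplicity. With $\mu$ ranging over the dominant $\mathbb Q$-weights of $F$ in $V_\chi$, set
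$$a_F=\min_{\mu(Y_i)>0}\frac{\rho_F(Y_i)}{\mu(Y_i)},\qquad b_F=\max_\mu\#\{i:\rho_F(Y_i)=a_F\,\mu(Y_i)\}.$$
Since $(a_G,b_G)=(a_\chi,b_\chi)$, the next statement contains Theorem 1.1.

**Theorem 1.2** (Exponents of a submanifold). *Let $M$ be non-degenerate, with rational hull $F$. Assume either that*

1. *$M$ lies in no $X_L$ with $L\subsetneq F$, or that*
2. *the Zariski closure of $M$ is defined over $\overline{\mathbb Q}$.*

*Then $F$ is semisimple. If $F$ is $\mathbb Q$-isotropic, $M$ satisfies Khintchine's theorem with exponents $(a_F,b_F)$. Otherwise every $x\in M$ is badly approximable: $\inf_v H(v)^\beta d(x,v)>0$.*

One might hope for such a result on every non-degenerate submanifold. This is false.

**Proposition 1.3** (A curve without exponents). *There is a circle in the sphere $\mathbb S^2$ that does not consist of badly approximable points and satisfies Khintchine's theorem for no pair $(a,b)$.*

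### 1.2. Spaces of lattices

As in [KM2, dS], we reduce to a shrinking target problem for $(a_t)$. Shah [Sh] and P. Yang [YaP] proved qualitative equidistribution theorems for translates of curves. We use Shah's approximation by unipotent orbits and Yang's use of Kempf's instability theory.

Our targets have measure about $1/t$ at time $t$, so a rate is necessary, as in [BHZ]. Polynomial rates for unipotent flows are proved for particular groups in [LMW, YaL, LMWY, Li, LMY]. We need this tool for arbitrary groups, so we give a full proof in Sections 2 and 3.

Like those works, the proof combines a closing lemma, a dimension estimate and the spectral gap. Section 2 plays the role of [LMMS, LMMSW]. In Section 3, the slicing of boxes is adapted from Bénard and He [BH], and the product structure is modelled on Barreira, Pesin and Schmeling [BPS]. Theorem 1.2 is proved in Sections 4 and 5, and Proposition 1.3 in Section 6.

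## 2. Quantitative non-divergence

*Until the end of §4.1, $G$ is any simply connected semisimple $\mathbb Q$-group, identified with its real points. The lattice $\Gamma$ is a product of congruence subgroups of its $\mathbb Q$-simple factors, and $m_\Omega$ is the Haar probability on $\Omega=G/\Gamma$. In Sections 2 and 3, $(u_r)$ is a one-parameter unipotent subgroup projecting non-trivially to every $\mathbb Q$-simple factor.*

The positive constants $C$ and $\kappa$ may change from line to line. We give $G$ a right-invariant metric and a matrix norm. Each rational representation $V$ has a Euclidean norm and a $\Gamma$-stable lattice $V(\mathbb Z)$, and $\lambda_1$ denotes the first minimum of a lattice. We write $\mathcal S$ and $\mathcal S_2$ for the $L^\infty$ and $L^2$ Sobolev norms on $\Omega$ of a fixed large order. We use three known results.

**Mixing** (property $(\tau)$; see [EMMV, §4]). If $g_i$ are the components of $g$ in the $\mathbb Q$-simple factors, then
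$$|m_\Omega((\varphi\circ g)\varphi')-m_\Omega(\varphi)m_\Omega(\varphi')|\ll(\min_i\|g_i\|)^{-\kappa}\mathcal S_2(\varphi)\mathcal S_2(\varphi').$$

**Reduction** [Bo]. Every point of $\Omega$ has a lift $g$ with $\|g\|\ll\lambda_1(\operatorname{Ad}(g)\mathfrak g(\mathbb Z))^{-C}$.

**Non-divergence** [KM1, Theorem 5.2; dS, Proposition 8.1.1]. Let $q_x$ be Euclidean norms on $V$, for $x$ in a ball $B$. Suppose the squared covolumes of rational subspaces are polynomials in $x$ of bounded degree. Alternatively, suppose they lie in a fixed finite-dimensional space of analytic functions and $B$ is small enough. If each covolume has supremum $\gg1$ on $B$, then $\lambda_1(V(\mathbb Z),q_x)\ge\varepsilon$ outside a proportion $O(\varepsilon^\kappa)$ of $B$.

A family $g:B\to G$ is *$\Delta$-expanding in $V$* if $\sup_B\|g(x)v\|\ge\Delta$ for every non-zero $v\in V(\mathbb Z)$. It is *regular* if it has the form $r\mapsto u_rg$, or the form $x\mapsto z(x)gf(x)$ with $z,f$ fixed analytic maps and $B$ small enough. In both cases $g\in G$ is arbitrary.

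Let $V^\sharp$ be the invariant complement of the fixed vectors in $\bigwedge V$. Choose $V^\sharp(\mathbb Z)$ to contain the projection of $\bigwedge V(\mathbb Z)$. The Plücker vector of a non-invariant rational subspace then has a non-zero projection in $V^\sharp(\mathbb Z)$.

**Lemma 2.1.** *Suppose $V$ has no non-zero fixed vector, and let $g(x)$ be a regular family that is $L$-expanding in $V^\sharp$, with $L\ge1$. Outside a proportion $O(L^{-\kappa})$ of $x$, the family $(u_rg(x))_{0\le r\le L}$ is $L^\kappa$-expanding in $V$.*

*Proof.* Put $q_x(v)^2=\|g(x)v\|^2+\|u_Lg(x)v\|^2$. The covolume of a non-invariant rational subspace has supremum $\gg L$, by hypothesis. On an invariant rational subspace $E\ne0$, an $\mathrm{SL}_2$ containing $(u_r)$ acts non-trivially, so the covolume is $\gg\|u_L|_E\|\gg L$. Apply non-divergence to $L^{-1/\dim V}q_x$, with $\varepsilon=L^{-1/(2\dim V)}$. ∎

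**Proposition 2.2** (Escape from subvarieties). *For each degree $e$ there are $\kappa>0$ and a rational representation $V_e$ without non-zero fixed vector, with the following property. Let $(u_rg)_{0\le r\le R}$ be $\delta^{-1}$-expanding in $V_e$, with $R\ge\delta^{-1}\ge1$. Let $p$ be a polynomial function on $G$ of degree at most $e$ and norm one. Then the proportion of $r$ for which some $\gamma_r\in\Gamma$ satisfies*
$$\|u_rg\gamma_r\|\le\delta^{-\kappa},\qquad|p(u_rg\gamma_r)|\le\delta$$
*is $O(\delta^\kappa)$.*

*Proof.* Let $W$ be the dual of this space of polynomials, and $w_0\in W(\mathbb Z)$ the evaluation at $1$. Then $p(g)=\langle p,gw_0\rangle$, and $Gw_0$ spans $W$. Take $V_e=W^{\sharp\sharp}$ and $n=\dim W$. Fix a large integer $K$. Put $L_i=L_0^{K^i}$, where $L_0$ is the largest power of $2$ with $L_{n+1}\le\delta^{-1}$. We may assume that $\delta$ is small and that $\delta^{-\kappa}\le L_0$.

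Discard those $r$ for which the polynomial $r'\mapsto p(u_{r'}g\gamma_r)$ exceeds $\delta^{1/2}$ in modulus somewhere on $[\lfloor r\rfloor,\lfloor r\rfloor+1]$. Only $O(\delta^{-C\kappa})$ elements $\gamma_r$ occur in a unit interval. By the Remez inequality, we have therefore discarded a proportion $O(\delta^\kappa)$, if $\kappa$ is small. Call the remaining set $A$.

For a dyadic interval $I$ of length $L_i$, with $i\le n$, let $E(I)$ be the span of the vectors $\gamma_rw_0$, $r\in A\cap I$. For $r,r'\in A\cap I$, polynomial growth gives
$$\|u_rg\gamma_{r'}w_0\|\le L_i^C,\qquad|\langle p,u_rg\gamma_{r'}w_0\rangle|\le\delta^{1/2}L_i^C.$$
The determinant of $n$ such vectors is less than the covolume of $u_rgW(\mathbb Z)$, so $E(I)\ne W$. If $A\cap I\ne\emptyset$, the subspace $E(I)$ is therefore not invariant. It gives a non-zero $v_I\in W^\sharp(\mathbb Z)$ with $\|u_rgv_I\|\le L_i^C$ on $A\cap I$.

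The $n+1$ subspaces attached to a point $r\in A$ are nested, so two consecutive ones coincide. Thus $r$ lies in an interval $I$ of some length $L_{i+1}$ with $\|u_rgv_I\|\le L_i^C$.

By Lemma 2.1, all but a proportion $O(L_{i+1}^{-\kappa'})$ of the intervals of this length satisfy $\sup_I\|u_rgv_I\|\gg L_{i+1}^{\kappa'}$. Here $C$ and $\kappa'$ do not depend on $K$. In such an interval, Remez bounds the proportion of these points $r$ by $O(L_0^{-1})$, for $K$ large. Sum over $i$. ∎

## 3. Unipotent flows in $G/\Gamma$

This section proves the following estimate.

**Theorem 3.1** (Equidistribution with a rate). *There are $\kappa>0$ and a rational representation $V$ without non-zero fixed vector such that, whenever $(u_rg)_{0\le r\le R}$ is $\Delta$-expanding in $V$,*
$$\Big|\frac1R\int_0^R\varphi(u_rg\Gamma)\,dr-m_\Omega(\varphi)\Big|\ll\Delta^{-\kappa}\mathcal S(\varphi).$$

We show that a counterexample yields a measure which is nearly a product for many pairs of foliations, but has deficient dimension. Moving along these foliations then gives a contradiction.

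### 3.1. A holonomy map

By Jacobson–Morozov, $(u_r)$ is the image of the upper unipotent group under a morphism $\mathrm{SL}_2\to G$. Let $A_s$ be the image of $\operatorname{diag}(e^s,e^{-s})$. Write $\mathfrak g=\bigoplus_{|i|\le m}\mathfrak g_i$, where $A_s$ acts on $\mathfrak g_i$ by $e^{is}$. Let $Q$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\le0}$, and $N$ its unipotent radical. Put $k=\dim N$ and $Q_\rho=u_{-\rho}Qu_\rho$.

For $0<|\rho|\le1$, the Bruhat decomposition of $\mathrm{SL}_2$ gives $n_\rho\in N$ with
$$\operatorname{Ad}(u_{-\rho})\mathfrak g_{\le i}=\operatorname{Ad}(n_\rho)\mathfrak g_{\ge-i},\qquad\|n_\rho\|\ll|\rho|^{-C}.\tag{1}$$
Hence $Q_\rho N$ is Zariski open, and the relation $g\in Q_\rho\pi_\rho(g)$ defines $\pi_\rho(g)\in N$, rationally in $(\rho,g)$.

This map is stable in the following sense. Suppose $g$ is within $\delta$ of $q\nu$, with $q\in Q_\rho$ and $\nu\in N$ bounded. By (1), $\pi_\rho(g)$ is then defined and within $O(\delta|\rho|^{-C})$ of $\nu$, provided this quantity is small.

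For $g_0,\dots,g_k\in G$ and $\rho_1,\dots,\rho_k\in\mathbb R$, set
$$\nu_0=1,\qquad\nu_i=\pi_{\rho_i}(\nu_{i-1}g_{i-1}g_i^{-1}).\tag{2}$$

**Lemma 3.2.** *The Jacobian of $(\rho_1,\dots,\rho_k)\mapsto\log\nu_k$ is a non-zero rational function $p_1/p_2$ on $\mathbb R^k\times G^{k+1}$.*

*Proof.* Let $\Pi_\rho$ be the projection onto $\mathfrak g_{<0}$ along $\operatorname{Lie}Q_\rho$. If $g_{i-1}g_i^{-1}=\exp(tv_i)$, then $\log\nu_k=t\sum_i\Pi_{\rho_i}v_i+O(t^2)$. It suffices to show that the vectors $(\partial_\rho\Pi_\rho)v$ span $\mathfrak g_{<0}$.

If a linear form $\alpha$ kills them, then $\alpha\circ\Pi_\rho$ is independent of $\rho>0$. So it vanishes on all the spaces $\operatorname{Ad}(u_{-\rho})\mathfrak g_{\le0}$. These span $\mathfrak g$, since $\mathfrak g_{\le0}$ contains every lowest weight vector. Thus $\alpha=0$. ∎

We take $V=\mathfrak g^\sharp\oplus V_e$, with $e=\deg p_1$.

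### 3.2. Entropy

Suppose Theorem 3.1 fails. For each $n$ there are then $g,R,\Delta$ and $\varphi$, with $m_\Omega(\varphi)=0$ and $\mathcal S(\varphi)\le1$, whose orbit average exceeds $n\Delta^{-1/n}$ in modulus. Put $T=\Delta^{1/n}>n$ and $\ell=n^{-1/2}\log\Delta$. Minkowski's theorem gives $R\gg\Delta^\kappa$. As $n\to\infty$,
$$\ell\to\infty,\qquad\log T=o(\ell),\qquad\ell=o(\log\Delta).$$
The set
$$S=\Big\{r\in[0,R]:\Big|e^{-\ell}\int_0^{e^\ell}\varphi(u_{r+r'}g\Gamma)\,dr'\Big|\ge\frac1{2T}\Big\}$$
has measure at least $R/4T$. Let $r$ be uniform on $S$. For fixed $s\ge0$, put $y_s=A_{-s\ell}u_rg\Gamma$, and let $w_s$ be its lift given by reduction theory.

The points $y_s$ lie on an orbit of length $Re^{-2s\ell}$ which is $\Delta^{1/2}$-expanding in $V$. Their density on it is at most $4T$. Non-divergence in $\mathfrak g$ gives $\mathbb P(\|w_s\|>e^j)\ll Te^{-\kappa j}$. Together with Proposition 2.2, this yields, for fixed $c>0$ and large $n$,
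$$\mathbb E\log\|w_s\|=o(\ell),\qquad\mathbb P(|p(w_s)|\le e^{-c\ell})\le e^{-\kappa c\ell}.\tag{3}$$
Here $p$ is any polynomial of degree at most $e$ and norm one, and $\kappa$ does not depend on $s$ or $c$.

Cut $\mathbb R$ into intervals of length $e^{2s\ell}$. Draw $r'$ uniformly from the part of $S$ in the interval containing $r$, and put $\rho=e^{-2s\ell}(r'-r)$. If $\vartheta$ is the density of $S$ in that interval, then $\mathbb E(1/\vartheta)\ll T$. Consequently:

> $(\ast)$ The point $u_\rho y_s$ has the same law as $y_s$. The law of $\rho$ given $r$ has mean relative entropy $o(\ell)$ with respect to the uniform law on $[-1,1]$. Both $\mathbb E\log(1/|\rho|)$ and the mutual information of $\rho$ and $r$ are $o(\ell)$.

A *shape* is a subadditive function $\sigma:\{-m,\dots,m\}\to\mathbb Q_{\ge0}$. Sums and maxima of shapes are shapes, and so is every function with values in an interval $[c,2c]$. Write $\iota(i)=i$ and $\iota^\pm=\max(\pm\iota,0)$, and let $\mathbf 1_j$ be the indicator of $\{i\ge j\}$. Then $\iota^\pm$ are shapes, as are $\mathbf 1_j$ and $1-\mathbf 1_j$ for $j=0,1$. Put
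$$|\sigma|=\sum_i\sigma(i)\dim\mathfrak g_i,\qquad\Lambda_\sigma=\{v\in\mathfrak g:\|v_i\|\le c_0e^{-\ell\sigma(i)}\text{ for all }i\},$$
where $c_0$ is small and fixed.

We have $[\Lambda_\sigma,\Lambda_\sigma]\subset O(c_0)\Lambda_\sigma$. By the Campbell–Hausdorff formula, a maximal packing gives a *$\sigma$-partition* of $G$ or $\Omega$: each cell lies between $\exp(\Lambda_\sigma/4)\xi$ and $\exp(\Lambda_\sigma)\xi$ for some $\xi$. Comparing volumes in $G$, a set $\exp(4\Lambda_\sigma)\xi$ meets $O(e^{\ell(|\sigma'|-|\sigma|)})$ cells of a $\sigma'$-partition when $\sigma\le\sigma'$. In particular, the Shannon entropy $\mathbf H(y;\sigma)$ of the cell containing a random point $y$ is independent of the partition, up to $O(1)$.

**Lemma 3.3.** *Let $y\in\Omega$ be random, with a lift $w$ such that $\mathbb E\log\|w\|=o(\ell)$. Then $\mathbf H(w;\sigma)=\mathbf H(y;\sigma)+o(\ell)$. Suppose moreover that $y\in Z(\xi)$, where $\xi$ is a discrete random variable and $m_\Omega(\exp(4\Lambda_\sigma)Z(\xi))\ll e^{-c\ell}$. Then*
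$$\mathbf H(y;\sigma)\le\mathbf H(\xi)+(|\sigma|-c)\ell+o(\ell).$$

*Proof.* Condition on $j=\lceil\log\|w\|\rceil$, which has entropy $o(\ell)$. The projection to $\Omega$ is at most $O(e^{Cj})$-to-one on $\{\|g\|\ll e^j\}$. So the cell of $y$ has measure $\gg e^{-Cj-\ell|\sigma|}$, and it leaves $O(e^{Cj})$ choices for the cell of $w$. Conversely, the cell of $w$ leaves $O(1)$ choices for that of $y$. ∎

After passing to a subsequence, we define the *defect*, for all rational $s\ge0$ and all shapes, by
$$D_s(\sigma)=|\sigma|-\lim\mathbf H(y_s;\sigma)/\ell.$$

**Proposition 3.4.** *Whenever all the arguments are shapes:*

- **(a)** $D_s(0)=0$, and $0\le D_s(\sigma')-D_s(\sigma)\le|\sigma'|-|\sigma|$ for $\sigma\le\sigma'$;
- **(b)** $D_s(\sigma)+D_s(\sigma')\le D_s(\sigma\vee\sigma')+D_s(\sigma\wedge\sigma')$;
- **(c)** $D_{s+\tau}(\sigma+\tau\iota)=D_s(\sigma)$;
- **(d)** $D_s(c+\tau\mathbf 1_j)+D_s(c+\tau\mathbf 1_{1-j})\le D_s(c)+D_s(c+\tau)$;
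- **(e)** $D_0(m+1)>0$;
- **(f)** $D_{s+\tau}(c+\tau\iota^+)\ge D_s(c)+D_{s+\tau}(c)$ for $\tau\ge Cc$.

*Proof.* The packing bound and Lemma 3.3 give (a). Translation by $A_{\tau\ell}$ gives (c).

For (b), work in $G$ with $w=w_s$. The $\sigma$-cell and the $\sigma'$-cell together determine the $(\sigma\vee\sigma')$-cell up to $O(1)$ choices. Each of them likewise determines the $(\sigma\wedge\sigma')$-cell. Apply submodularity of entropy.

For (d), let $\mathcal L$ be the $(c+\tau\mathbf 1_{1-j})$-cell of $w$, and $\mathcal C$ the $(c+\tau\mathbf 1_j)$-cell of $u_\rho w$. By (1), the spaces $\mathfrak g_{\le-j}$ and $\operatorname{Ad}(u_{-\rho})\mathfrak g_{\le j-1}$ are complementary, at an angle $\gg|\rho|^C$. Thus $(\rho,\mathcal L,\mathcal C)$ leaves $O(|\rho|^{-C})$ choices for the $(c+\tau)$-cell of $w$. By $(\ast)$,
$$\mathbf H(w;c+\tau)\le\mathbf H(\mathcal L,\mathcal C\mid\rho)+o(\ell),\qquad\mathbf H(\mathcal C)=\mathbf H(w;c+\tau\mathbf 1_j)+o(\ell).\tag{4}$$
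Given $\rho$, each of $\mathcal L$ and $\mathcal C$ determines the $c$-cell up to $O(1)$ choices. Conclude as in (b), using $|\mathbf 1_j|+|\mathbf 1_{1-j}|=\dim G$.

For (e), the average defining $S$ is an $O(e^{m\ell})$-Lipschitz function on $\Omega$. By mixing, its variance is $O(e^{-\kappa\ell})$. Hence $\exp(4\Lambda_{m+1})u_Sg\Gamma$ has measure $O(T^2e^{-\kappa\ell})$, and Lemma 3.3 applies.

For (f), let $\xi$ be the pair of $c$-cells of $y_s$ and $y_{s+\tau}$. The set of possible $y_{s+\tau}$, thickened by $\exp(4\Lambda_{c+\tau\iota^+})$, lies in $B_1\cap A_{-\tau\ell}B_2$ for two balls of radius $O(e^{-c\ell})$. Apply mixing to smooth majorants of these balls. For $\tau\ge Cc$, the intersection has measure $O(e^{-2c\ell\dim G})$. Apply Lemma 3.3 again. ∎

### 3.3. Product structure

Put $J_s(B)=D_s(B)-D_s(B\mathbf 1_0)-D_s(B\mathbf 1_1)$. This is non-negative by (d).

**Proposition 3.5.** *There is $\eta>0$ such that, for every $\varepsilon>0$, some integers $s\ge0$ and $B\ge1$ satisfy*
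$$J_s(B)\le\varepsilon B,\qquad D_s(B\mathbf 1_1)\ge\eta B.$$

*Proof. Step 1: the defect persists.* Put $\gamma_j(c)=D_{s+\tau}(c+\tau\mathbf 1_j)-D_{s+\tau}(c)$, which is $O(\tau)$. For $c\ge3m\tau$, apply (b) to $(c+\tau\iota)\wedge(c+j\tau)$ and the constant $c+(j-1)\tau$. Summing over $j$ gives
$$D_s(c)=D_{s+\tau}(c+\tau\iota)\le D_{s+\tau}(c-m\tau)+\sum_{j=1-m}^m\gamma_j(c+(j-1)\tau).$$
Now sum over $c\in\{\tau,2\tau,\dots,B-\tau\}$. The terms with $c<3m\tau$ are $O(\tau)$, so
$$\sum_c\big(D_{s+\tau}(c)-D_s(c)\big)\ge\sum_{j=1}^m\Big[D_{s+\tau}(B)-\sum_c\big(\gamma_j(c)+\gamma_{1-j}(c)\big)\Big]-O(\tau).\tag{5}$$
The implied constant depends only on $G$, and every bracket is non-negative by (d).

Multiply by $\tau$, iterate in $s$, and let $\tau\to0$. This shows that $\int_0^BD_s(c)\,dc$ is non-decreasing in $s$. With $c_1=2m+2$, properties (a) and (e) then give $D_s(c_1)\ge D_0(m+1)/2>0$ for all $s$.

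*Step 2: averaging.* Let $D$ be a limit point of the averages of $D_0,\dots,D_s$ as $s\to\infty$. It satisfies (a) and (b), and $D(\sigma+\tau\iota)=D(\sigma)$ for integers $\tau$. For any shape $\sigma$, consider
$$\tau\mapsto D(\sigma+\tau\iota^+)-D(\sigma)=D(\sigma+\tau\iota^-)-D(\sigma).$$
This function is superadditive on $\mathbb N$, by (b) applied to $\sigma+\tau\iota^+$ and $\sigma+\tau'\iota^-$. It differs from $D(\tau\iota^+)$ by a bounded amount. With $\theta=\lim D(\tau\iota^+)/\tau$, we obtain
$$D(\sigma+\tau\iota^\pm)\le D(\sigma)+\theta\tau.\tag{6}$$
By (f), $D(c_1+\tau\iota^+)\ge2D(c_1)>0$ for large $\tau$, so $\theta>0$. Hence, for large $B$,
$$D(B\mathbf 1_1)\ge D(\lfloor B/m\rfloor\iota^+)\ge2\eta B,\qquad\eta=\theta/4m.$$

*Step 3: independence.* Apply (b) to $B$ and $B\iota^\pm$, and use (6). As $B\to\infty$, this gives
$$D(B\mathbf 1_j)\ge D(B)-D(B(1-\mathbf 1_j))-o(B)\qquad(j=0,1).$$
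Next apply (b) to $B(1-\mathbf 1_j)\vee c$ and $c+\mathbf 1_j$, and sum over the integers $0\le c<B$:
$$D(B)-D(B(1-\mathbf 1_j))\ge\sum_c\big(D(c+\mathbf 1_j)-D(c)\big).$$
Finally, average (5) over $s$, with $\tau=1$. Its left side telescopes, so the last sums for $j=0$ and $j=1$ add up to at least $D(B)-O(1)$.

Thus the limiting average of $J_s(B)$ is $o(B)$. Since $D_s(B\mathbf 1_1)\le kB$, a limiting proportion at least $\eta/k$ of the $s$ satisfy $D_s(B\mathbf 1_1)\ge\eta B$. For large $B$, Markov's inequality provides one of them with $J_s(B)\le\varepsilon B$. ∎

### 3.4. End of the proof of Theorem 3.1

Take $s$ and $B$ from Proposition 3.5, with $\varepsilon$ small in terms of $\eta$. Put $\delta=e^{-B\ell}$ and $w=w_s$, and let $\mu$ be the law of $w$. Let $\mathcal L$ be the $B\mathbf 1_0$-cell of $w$, and $\mathcal C$ the $B\mathbf 1_1$-cell of $u_\rho w$. By (4), the mutual information of $\mathcal L$ and $(\rho,\mathcal C)$ is at most $\varepsilon B\ell+o(\ell)$.

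Since $J_s(B)\ge0$, the $B$-cell of $w$ has entropy at most $(k-\eta)B\ell+o(\ell)$ given $\mathcal L$. Let $Z(\mathcal L)$ be the union of the $B$-cells of conditional probability at least $\delta^{k-\eta/2}$. There are at most $\delta^{-k+\eta/2}$ of them. Markov's inequality gives $\mathbb P(w\in Z(\mathcal L))\ge\eta/3k$.

Start with $w^0=g_0$ of law $\mu$. For $i=1,\dots,k$, draw in turn:

1. $\rho_i$, from the law of $\rho$ given $w=w^{i-1}$;
2. $w^i$, from the law of $w$ given that $\rho=\rho_i$ and that $\mathcal C$ is the cell of $u_{\rho_i}w^{i-1}$;
3. $g_i$, from $\mu$ conditioned on the cell $\mathcal L(w^i)$.

Each pair $(w^i,\rho_i)$ has the law of $(w,\rho)$. Let $\mathbb P_1$ be the law of $(g_0,\rho_1,g_1,\dots,\rho_k,g_k)$. Let $\mathbb P_0$ be the product law in which each $g_i$ has law $\mu$ and each $\rho_i$ is uniform on $[-1,1]$.

In the chain rule for relative entropy, each $\rho_i$ contributes $o(\ell)$, by $(\ast)$. Each $g_i$ contributes at most the mutual information above, by the data processing inequality. Therefore
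$$\mathrm{KL}(\mathbb P_1\,\|\,\mathbb P_0)\le k\varepsilon B\ell+o(\ell).\tag{7}$$

Fix $\zeta>0$ small in terms of $\eta$. With probability $1-o(1)$, all $|\rho_i|\ge\delta^\zeta$ and all $\|g_i\|\le\delta^{-\zeta}$. Moreover, $w^{i-1}(w^i)^{-1}$ is within $O(\delta)$ of a bounded element of $Q_{\rho_i}$, and $w^ig_i^{-1}$ is within $O(\delta)$ of a bounded element of $N$. By induction and the stability of $\pi_\rho$, the elements (2) are then defined, and $\nu_ig_i$ is within $\delta^{1-C\zeta}$ of $w^i$. So the event
$$\mathcal A=\{\max_i\|g_i\|\le\delta^{-\zeta},\ \operatorname{dist}(\nu_kg_k,Z(\mathcal L(g_k)))\le\delta^{1-C\zeta}\}$$
has $\mathbb P_1(\mathcal A)\ge\eta/4k$.

Apply (3) to one variable $g_i$ at a time, and then Remez to the $\rho_i$. This gives $\mathbb P_0(|p_1|\le\delta^{\eta/8})\le\delta^{\kappa\eta}$. On the rest of $\mathcal A$, the Jacobian of Lemma 3.2 is at least $\delta^{\eta/8+C\zeta}$ in modulus.

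For fixed $(g_i)$, the event $\mathcal A$ confines $\nu_k$ to a subset of $N$ of volume at most $\delta^{\eta/2-C\zeta}$. By Bézout, each point has $O(1)$ regular preimages. The area formula now gives $\mathbb P_0(\mathcal A)\le\delta^{\kappa_1}$, where $\kappa_1>0$ does not depend on $\varepsilon$, $s$ or $B$.

But $\mathbb P_1(\mathcal A)\log(1/\mathbb P_0(\mathcal A))\le\mathrm{KL}(\mathbb P_1\|\mathbb P_0)+\log2$. For $\varepsilon<\eta\kappa_1/4k^2$ and large $n$, this contradicts (7). ∎

## 4. Diagonal flows in $G/\Gamma$

We now pass from unipotent orbits to translates of submanifolds. We then check the resulting hypothesis in the rational hull.

### 4.1. Equidistribution

**Theorem 4.1** (Translates of a submanifold). *Let $Y_0\in\mathfrak g$ be such that $\operatorname{ad}Y_0$ is diagonalizable with integer eigenvalues, and let $f$ be an analytic map from a Euclidean ball to $G$. Assume:*

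**(E)** *On every sub-ball, and for every rational $V$ without non-zero fixed vector, there is $c>0$ such that $e^{tY_0}f(x)$ is $e^{ct}$-expanding in $V$ for all large $t$.*

*Then almost every point has a neighbourhood $B$ such that, for some $\kappa>0$, all $t\ge0$ and all $\omega\in C^1_c(B)$,*
$$\Big|\int\omega(x)\varphi(e^{tY_0}f(x)\Gamma)\,dx-m_\Omega(\varphi)\int\omega\Big|\ll e^{-\kappa t}\|\omega\|_{C^1}\mathcal S(\varphi).$$

*Proof.* We use induction on the number of $\mathbb Q$-simple factors. Write $g_t(x)=e^{tY_0}f(x)$. Let $q$ be the largest eigenvalue of $\operatorname{ad}Y_0$ occurring in one of the maps $(\partial_if)f^{-1}$, say for $i=1$. Let $E(x)$ be the corresponding component.

If $q\le0$, then $g_t(x)g_t(x_0)^{-1}$ stays bounded, and Minkowski's theorem contradicts (E). So $q\ge1$, and $E(x)$ is nilpotent. There are finitely many nilpotent orbits, and they are semi-algebraic. Near almost every point we can therefore write $\exp(rE(x))=z(x)^{-1}u_rz(x)$, with $z$ analytic and $(u_r)$ fixed and non-trivial.

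Write $G=G'\times G''$, where $G'$ is the product of the factors to which $(u_r)$ projects non-trivially. We may take $z(x)\in G'$.

The curve $y(r)=g_t(x+re^{-qt}e_1)g_t(x)^{-1}$ satisfies $y'y^{-1}=E(x)+O((1+r)e^{-t})$. Since $\operatorname{Ad}\exp(rE(x))$ grows polynomially, $y(r)$ is within $O(e^{-t/2})$ of $\exp(rE(x))$ for $0\le r\le R=e^{\varepsilon t}$, if $\varepsilon$ is small. Translate $x$ and average over $r$. Up to an admissible error, the integral becomes
$$\int\omega(x)\,\frac1R\int_0^R\varphi\big(z(x)^{-1}u_rz(x)g_t(x)\Gamma\big)\,dr\,dx.$$

By (E) and Lemma 2.1, Theorem 3.1 applies in $G'$ with $\Delta=R^\kappa$, outside a proportion $O(R^{-\kappa})$ of $x$. We may thus replace $\varphi$ by its average over the $G'$-orbits. The induction hypothesis for $G''$ finishes the proof. ∎

### 4.2. Linear stability

*We return to the notation of Section 1. The submanifold $M$ is non-degenerate, with rational hull $F$, and $\mathfrak f=\operatorname{Lie}F$.*

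A maximal $\mathbb R$-split subalgebra of $\mathfrak f$ contains finitely many conjugates of $Y$. The stabilizer in $F$ of a point of $X_F$ is parabolic. So $X_F$ is a finite union of compact $F(\mathbb R)^\circ$-orbits, and the same holds for every reductive subgroup.

Being connected, $M$ lies in a single orbit $x_0F(\mathbb R)^\circ$. We can choose $x_0=Ps_0$ with a grading $Y_0=\operatorname{Ad}(s_0^{-1})Y\in\mathfrak f$ defined over $\overline{\mathbb Q}$. Locally on $M$, write $x=x_0f(x)$ with $f$ analytic, and put $Y_x=\operatorname{Ad}(f(x)^{-1})Y_0$.

Call $Z\in\mathfrak g$ *hyperbolic* if $\operatorname{ad}Z$ is diagonalizable over $\mathbb R$. Let $P_Z$ be the parabolic subgroup corresponding to its non-positive eigenvalues. We write $\langle\cdot,\cdot\rangle$ for the Killing form of $\mathfrak g$.

**Lemma 4.2.** *Let $Z\in\mathfrak f$ be hyperbolic and non-zero. For $x$ in a dense subset of $M$, there are commuting elements $Y'\in\operatorname{Ad}(F\cap P_{Y_x})Y_x$ and $Z'\in\operatorname{Ad}(F\cap P_Z)Z$ with $\langle Y',Z'\rangle<0$.*

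*Proof.* The group $P_Z$ contains a conjugate of the unipotent radical opposite to $P$. Its open orbit therefore contains a translate of the big cell, hence a dense subset of $M$. For $x$ in this orbit, $\operatorname{Lie}P_{Y_x}+\operatorname{Lie}P_Z=\mathfrak g$.

The two parabolic subgroups of $F$ contain a common maximal $\mathbb R$-split torus. Choose $Y'$ and $Z'$ in its Lie algebra. No root of $G$ is positive on both, so $\alpha(Y')\alpha(Z')\le0$ for every root $\alpha$.

The rational element $Y$ is non-zero in every $\mathbb R$-simple factor, and two hyperplanes cannot cover an irreducible root system. So one of these products is negative. Sum over $\alpha$. ∎

If $Y_0$ had a central component $Z\ne0$ in $\mathfrak f$, we would get $\langle Y',Z'\rangle=\langle Z,Z\rangle>0$, which is impossible. By minimality, *$F$ is semisimple and $Y_0$ is non-zero in each of its $\mathbb Q$-simple factors.* From now on we replace $F$ by its simply connected cover.

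**Lemma 4.3.** *Let $v$ be a vector in a real representation of $F$. Suppose $e^{tY_x}v$ stays bounded as $t\to+\infty$, for all $x$ in a non-empty open subset of $M$. Then the orbit of $v$ is closed, its connected stabilizer $L$ is reductive, and $M\subset X_L$.*

*Proof.* Suppose the orbit is not Zariski closed. An equivariant polynomial map vanishing exactly on its boundary [Ke, Lemma 1.1] sends $v$ to a vector $v'\ne0$. This vector has the same boundedness property, and $0$ lies in its orbit closure.

For hyperbolic $Z\in\mathfrak f$, let $\Phi(Z)$ be the largest eigenvalue of $Z$ occurring in $v'$. This number is unchanged when $Z$ is conjugated by $F\cap P_Z$, and $\Phi$ is sublinear on each split subalgebra. Only finitely many sets of weights occur, so $\Phi$ attains its minimum on the unit hyperbolic elements, at some $Z$. The minimum is negative, by the Hilbert–Mumford criterion over $\mathbb R$ [Ke].

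Take $Y'$ and $Z'$ from Lemma 4.2. We have $\Phi(Y')\le0$. For small $\varepsilon>0$, the element $Z'+\varepsilon Y'$ is shorter than $Z$ and satisfies $\Phi(Z'+\varepsilon Y')\le\Phi(Z)$. This contradicts minimality.

So the orbit is closed, and $L$ is reductive by Matsushima's criterion. Grade everything by $Y_x$, and let $w=\lim e^{tY_x}v$, which lies in $F(\mathbb R)v$. For large $t$, write $e^{tY_x}v=e^\zeta e^\xi w$, with $\zeta\in\mathfrak f_{<0}$ and $\xi\in\mathfrak f_{\ge0}$. Then
$$e^\xi w\in(w+V_{<0})\cap V_{\ge0}=\{w\}.$$
Thus $v=pw$ with $p\in F\cap P_{Y_x}$, and the grading $\operatorname{Ad}(p)Y_x$ kills $v$. Hence $x\in X_L$. Analytic continuation gives $M\subset X_L$. ∎

**Proposition 4.4.** *Under either hypothesis of Theorem 1.2, the triple $(F,Y_0,f)$ satisfies* (E).

*Proof.* Grade $V$ by $Y_0$, and let $V_M=\bigcap_xf(x)^{-1}V_{\le0}$. By analyticity, this subspace is the same for every ball $B$. Lemma 4.3 shows that $\bigcap_xf(x)^{-1}V_{<0}=0$. Equivalence of norms then gives
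$$\sup_B\|e^{tY_0}f(x)v\|\gg\max\big(\|v\|,\ e^{\kappa t}\operatorname{dist}(v,V_M)\big).$$
Under hypothesis 1, Lemma 4.3 gives $V_M=0$, and we are done.

Under hypothesis 2, the same lemma and the minimality of $F$ give $V_M\cap V(\mathbb Q)=0$. The morphism $x_0f\mapsto f^{-1}V_{\le0}$ is defined over $\overline{\mathbb Q}$. So is $V_M$, which is the intersection of its values over the Zariski closure of $M$. Liouville's inequality gives $\operatorname{dist}(v,V_M)\gg\|v\|^{-C}$ for non-zero integral $v$. The maximum is therefore $\gg e^{\kappa t/(C+1)}$. ∎

## 5. Khintchine's theorem

We now prove Theorem 1.2. Choose $\Gamma\subset F$ as in Section 2, preserving $V_\chi(\mathbb Z)$. To a point $f\Gamma$ of $\Omega=F/\Gamma$, attach the lattice $s_0fV_\chi(\mathbb Z)$. With $s_x=s_0f(x)$, the point $y_t(x)=e^{tY_0}f(x)\Gamma$ corresponds to $a_ts_xV_\chi(\mathbb Z)$.

Let $\widetilde X$ be the cone over $X$, without $0$. Let $\pi^+$ be the projection onto $\mathbb Re_\chi$ along the other weight spaces. We use the correspondence of [dS, §2.3 and proof of Proposition 2.4.4]. For $\mathbf v\in V_\chi(\mathbb Z)$ representing $v\in X(\mathbb Q)$ and $t$ large, it states, locally uniformly in $x$:

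- **(C1)** If $\mathbf v$ is primitive and $d(x,v)\le e^{-t}$, then $\|a_ts_x\mathbf v\|\ll e^{-t/\beta}H(v)$.
- **(C2)** If $\|\pi^+(a_ts_x\mathbf v)\|\gg\|a_ts_x\mathbf v\|$, then $d(x,v)\ll e^{-t}$ and $H(v)\ll e^{t/\beta}\|a_ts_x\mathbf v\|$.

If $F$ is anisotropic, $\Omega$ is compact, and (C1) shows that every point of $M$ is badly approximable. Assume from now on that $F$ is isotropic, and put $(a,b)=(a_F,b_F)$.

### 5.1. Neighbourhoods of infinity

Let $\Omega_r=\{\lambda_1\le r\}$. Let $\Omega'_r$ consist of the points whose lattice contains some $\mathbf v\in\widetilde X$ with $\|\mathbf v\|\le r$ and $\|\pi^+\mathbf v\|\ge c\|\mathbf v\|$.

**Proposition 5.1** (Volume of the targets). *If $c>0$ is small enough, then as $r\to0$,*
$$m_\Omega(\Omega_r')\asymp m_\Omega(\Omega_r)\asymp r^a|\log r|^{b-1}.$$

*Proof.* Finitely many rational translates of a Siegel set cover $\Omega$ with bounded multiplicity [Bo, §15]. Write the toral coordinate as $\exp(-\sum z_iY_i)$, with $z_i\ge-O(1)$. The Haar density is $e^{-\sum z_i\rho_F(Y_i)}$, and
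$$-\log\lambda_1=\max_\mu\sum_iz_i\mu(Y_i)+O(1).$$
For each dominant $\mu$, the sum is, up to a constant, a sum of independent exponential variables of rates $\rho_F(Y_i)/\mu(Y_i)$. Its tail is determined by the least rate and the multiplicity of that rate. This gives the estimate for $\Omega_r$.

We claim that, for every $\mathbf v\in\widetilde X$, the function $h\mapsto\pi^+(h\mathbf v)$ is not identically zero on $F'=s_0Fs_0^{-1}$. By Mostow [Mo], some inner product on $V_\chi$ makes $G$, $F'$ and $Y$ self-adjoint. For $\mathbf v=ge_\chi$, the function becomes $(e_\chi,g^*h^*e_\chi)$. The lines $h^*[e_\chi]$ cover a translate of $M$, which meets every translate of the big cell. Since $\pi^+$ does not vanish on the big cell, the claim follows.

By compactness, for every $\mathbf v\in\widetilde X$, a proportion $\gg1$ of the $h$ in a fixed ball of $F'$ satisfy $\|\pi^+(h\mathbf v)\|\ge c\|h\mathbf v\|$. By the Siegel decomposition in $G$, each of our lattices contains a vector of $\widetilde X$ of norm $O(\lambda_1)$. Fubini's theorem and the invariance of $m_\Omega$ now give $m_\Omega(\Omega'_r)\gg m_\Omega(\Omega_{r/C})$. ∎

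We may assume that $\psi\le1$. For any $c_1,c_2>0$ and $r_t=c_1\psi(e^{c_2t})^{1/\beta}$, we have
$$\sum_{t\in\mathbb N}m_\Omega(\Omega_{r_t})<\infty\iff I(\psi)<\infty.\tag{8}$$
To see this, group the $t$ dyadically and put $z_j=r_{2^j}^a$. We must compare $\sum2^jz_j(1+|\log z_j|)^{b-1}$ with $\sum2^jz_jj^{b-1}$. Both diverge if $z_j\ge2^{-j}$ infinitely often. The terms with $z_j\le4^{-j}$ have finite sum in both. For the remaining terms, $|\log z_j|\asymp j$.

By Proposition 4.4, it suffices to work in a ball $B$ where the conclusion of Theorem 4.1 holds. Let $\omega$ be any smooth probability density supported in $B$. Below, *smoothing* means convolution with a fixed smooth probability density on $F$ supported near $1$.

### 5.2. Convergent sum

Suppose $I(\psi)<\infty$. Replacing $\psi$ by $\max(\psi,1/u)$ preserves this. Given a solution $v$, choose $t\in\mathbb N$ with
$$e^{-t-1}<H(v)^{-\beta}\psi(H(v))\le e^{-t}.$$
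Then $H(v)\ge e^{t/(\beta+1)}$. By (C1), $y_t(x)\in\Omega_{r_t}$, where $r_t=C\psi(e^{t/(\beta+1)})^{1/\beta}$.

Apply Theorem 4.1 to the smoothed indicator of $\Omega_{2r_t}$. The event $y_t(x)\in\Omega_{r_t}$ has $\omega$-probability $O(m_\Omega(\Omega_{2r_t})+e^{-\kappa t})$. By (8) and Borel–Cantelli, almost every $x$ has only finitely many solutions.

### 5.3. Divergent sum

Suppose $I(\psi)=\infty$. Put $r_t=c_1\psi(e^{t/\beta})^{1/\beta}$, with $c_1$ small. Let $\varphi_t$ be the smoothed indicator of $\Omega'_{r_t}$. Set $m_t=m_\Omega(\varphi_t)$ and $h_t(x)=\varphi_t(y_t(x))$. Then
$$\sum_tm_t=\infty,\qquad\mathcal S(\varphi_t)\ll1,\qquad\mathcal S_2(\varphi_t)\ll m_t^{1/2}.$$

If $h_t(x)>0$, then (C2) gives $v$ with $H(v)\le Cr_te^{t/\beta}\le e^{t/\beta}$ and
$$d(x,v)\le Ce^{-t}\le C(Cr_t)^\beta H(v)^{-\beta}\le H(v)^{-\beta}\psi(H(v)).$$
For irrational $x$, infinitely many such $t$ give infinitely many $v$. It remains to show that $\sum h_t=\infty$ almost everywhere.

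Fix $\varepsilon$ small and then $K$ large. Cut $\mathbb N$ into the blocks $[(1+\varepsilon)^j,(1+\varepsilon)^{j+1})$. Keep only the blocks whose index lies in one residue class, modulo a large integer, on which $\sum m_t$ still diverges. Two retained times $t\le t'$ then fall into one of two cases.

- If $t'\le(1+\varepsilon)t$, apply Theorem 4.1 to $\varphi_t\cdot(\varphi_{t'}\circ e^{(t'-t)Y_0})$, whose norm is $O(e^{C\varepsilon t})$. Estimate its Haar integral by mixing.
- If $t'\ge Kt$, apply Theorem 4.1 at time $t'$ with the weight $\omega h_t$, whose $C^1$ norm is $O(e^{Ct})$.

In both cases,
$$|\operatorname{Cov}_\omega(h_t,h_{t'})|\ll e^{-\kappa(t'-t)}(m_t+m_{t'})+e^{-\kappa t'}.$$
A partial sum of the retained $h_t$ therefore has mean $\sum m_t+O(1)$ and variance $O(1+\sum m_t)$. By Chebyshev's inequality, the series diverges almost surely. This proves Theorem 1.2. ∎

## 6. Some examples

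**Zariski dense submanifolds.** Suppose an orbit in $X_F$ is open. Then $\mathfrak f$ contains all the positive eigenspaces of a grading. Being reductive, it contains the negative ones too, and so $F=G$. Theorem 1.1 therefore applies to every Zariski dense submanifold, including $X(\mathbb R)$ itself. For such a curve in $\operatorname{Grass}(l,n)$, with the Plücker height, the test is $\int\psi(u)^{l(n-l)}\,du/u$.

**Osculating flags.** Let $X$ be the variety of complete flags in $\mathbb R^n$, and $M$ the curve of osculating flags of $(1,x,\dots,x^{n-1})$. It is non-degenerate, because independent polynomials have non-zero Wronskian. Its rational hull is the principal $\mathrm{SL}_2$, for which $(a_F,b_F)=(\beta,1)$. For every $n$ and every height, the test is $\int\psi(u)\,du/u$.

**Circles.** On $\mathbb S^2$ with its usual height, $\beta=1$ and every circle is non-degenerate.

*Proof of Proposition 1.3.* Let $\psi_1(u)=1/\log u$ for large $u$. The circles through three rational points are dense in the space of circles. By Theorem 1.2, they have exponents $(1,1)$.

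Let $O_n$ be the union of the open balls $B(v,\psi_1(H(v))/H(v))$ with $H(v)\ge n$. The circles of which $O_n$ covers a proportion greater than $1-1/n$ form an open dense set. Hence, for a residual set of circles, almost every point is $\psi_1$-approximable.

The rational circles without rational points are also dense, since they include the $G(\mathbb Q)$-translates of $\{x_3=1/2\}$. Each such circle $M$ satisfies $d(M,v)\gg_M1/H(v)$. So there is a second residual set of circles $M$ such that, for arbitrarily large $T$,
$$d(M,v)>\frac1{T\,H(v)}\qquad\text{whenever }H(v)\le e^T.$$

Take $M$ in both sets, and choose such values $T_j\ge2T_{j-1}$. Put $\psi_2=1/T_j$ on $(e^{T_{j-1}},e^{T_j}]$. No point of $M$ is $\psi_2$-approximable, although $\int\psi_2(u)\,du/u=\infty$. Thus $\psi_2$ excludes every $a\le1$. The function $\psi_1$ excludes every $a>1$, and it also excludes bad approximability. ∎

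## 7. Conclusion

Two questions are left open.

**Liouville submanifolds.** The circle of Proposition 1.3 is approximated very closely by rational circles of different types. For an arbitrary non-degenerate $M$, is there a zero–one law whose series records the rational varieties $X_F$ close to $M$?

**Degenerate submanifolds.** For degenerate $M$ defined over $\overline{\mathbb Q}$, the almost sure exponent is given by [dS, Théorème 1.8]. Is there a Khintchine theorem at that exponent?
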